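\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}

\title{Edge Reconstruction Below M\"uller's Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reconstruction problems ask whether an object is determined by the isomorphism types of its substructures. A central example is Harary's conjecture from 1964 that every graph with at least four edges is determined by its edge-deleted subgraphs. In 1977, M\"uller proved this for $n$-vertex graphs with more than $n\log_2 n$ edges. We show that the order $n\log n$ can be beaten: for large $n$, every $n$-vertex graph with at least $50n\log_2\log_2 n$ edges is edge-reconstructible. We also show that the criterion behind M\"uller's theorem cannot by itself improve his bound by more than a factor of $2+o(1)$.
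\end{abstract}

\section{Introduction}

Several of the oldest open questions in graph theory concern the recovery of a graph from an unlabelled list of its subgraphs. The best known is the conjecture of Kelly \cite{Kelly} and Ulam \cite{Ulam} that every graph on at least three vertices is determined by its vertex-deleted subgraphs. We refer to Bondy \cite{Bondy} for a survey, and to Alon, Caro, Krasikov and Roditty \cite{ACKR} for similar questions about general group actions. The subject of this paper is the version in which edges are deleted. All logarithms are in base $2$.

\begin{definition}
The {\em edge-deck} of a graph $G$ is the multiset of isomorphism types of the graphs $G-e$, $e\in E(G)$. We call $G$ {\em edge-reconstructible} if every graph with the same edge-deck is isomorphic to $G$.
\end{definition}

Harary \cite{Harary} conjectured in 1964 that all graphs with at least four edges are edge-reconstructible. Using inclusion-exclusion, Lov\'asz \cite{Lovasz} proved this for graphs with $n$ vertices and $m>\frac12\binom n2$ edges. M\"uller \cite{Muller} then showed that $2^{m-1}>n!$ suffices, and hence so does $m>n\log n$. Nash-Williams \cite{NW} extracted from these proofs the following criterion: if $G$ is not edge-reconstructible, then every set of an even number of edges of $G$ equals $G\setminus X$ for some isomorphic copy $X$ of $G$ on the same vertex set.

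This criterion has been successful for graphs with additional structure. It yields the conjecture for graphs whose average degree exceeds roughly $2\log\Delta$, where $\Delta$ is the maximum degree (see \cite{Bondy}), and it underlies the proofs for claw-free graphs by Ellingham, Pyber and Yu \cite{EPY} and for large Hamiltonian graphs by Pyber \cite{Pyber}. For general graphs, however, it has to the best of our knowledge remained open since 1977 whether the order $n\log n$ in M\"uller's theorem can be lowered at all.

There is a concrete obstacle to doing so. Consider the bipartite graph which joins each subset of $[h]$ to its elements. It has $(\frac12-o(1))n\log n$ edges, and it satisfies the conclusion of Nash-Williams' criterion; see Proposition~\ref{prop:barrier}. So the criterion alone can gain at most a factor of $2+o(1)$. Our main result nevertheless reduces the required average degree from logarithmic to doubly logarithmic.

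\begin{theorem}\label{thm:main}
There is $n_0$ such that for all $n\ge n_0$, every graph with $n$ vertices and at least $50n\log\log n$ edges is edge-reconstructible.
\end{theorem}

We have not optimized the constant. Harary's conjecture for sparser graphs is not settled here.

Our approach has a parallel in the work of Gishboliner, Jin and Sudakov \cite{GJS} on families of graphs in which $G_1\setminus G_2$ is always isomorphic to $G_2\setminus G_1$. In their problem, too, a short counting argument loses a factor of $n!$, and they remove it by showing that few permutations really matter. Their extremal families are obtained by pairing up edges with an involution and selecting one edge from each ``choosable pair''. Such families resemble the family of copies of a counterexample to Harary's conjecture. For these copies, one can control where the edges of $X\setminus G$ lie, which the classical criterion does not do. We prove this in Lemma~\ref{lem:two}, and use it to count copies of $G$ while specifying the permutation on only a few vertices.

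\paragraph{Paper organization:}
Section~\ref{sec:basics} sets up an identity for the copies of a counterexample and derives from it both M\"uller's bound and Lemma~\ref{lem:two}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:concluding} discusses further questions. The example above is analysed in the appendix.

\section{Definitions, an Exchange Identity, and M\"uller's Bound}\label{sec:basics}

We identify a graph on $[n]$ with its edge set. Let $G,H$ be non-isomorphic graphs on $[n]$ with the same edge-deck, and let $m=|G|=|H|$. Let $\X$ be the set of all graphs on $[n]$ isomorphic to $G$ or to $H$. For a graph $X$ on $[n]$, put
\[
\eps(X)=\begin{cases}|\Aut(G)| & X\cong G,\\ -|\Aut(H)| & X\cong H,\\ 0&\text{otherwise.}\end{cases}
\]
The following form of Kelly's counting lemma \cite{Kelly} holds all the information that we need about the edge-deck.

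\begin{lemma}\label{lem:kelly}
For every graph $F$ on $[n]$, we have $\sum_{X\supseteq F}\eps(X)=\eps(F)$.
\end{lemma}
\begin{proof}
If $|F|\ge m$, then only the term $X=F$ can be nonzero. Suppose that $|F|<m$, so that $\eps(F)=0$. For a graph $Y$, let $N_Y$ be the number of $\pi\in S_n$ with $F\subseteq\pi(Y)$. The left-hand side equals $N_G-N_H$. For $Y\in\{G,H\}$, double counting gives $(m-|F|)N_Y=\sum_{e\in Y}N_{Y-e}$, which depends only on the edge-deck. Hence $N_G=N_H$.
\end{proof}

\begin{definition}[Bad pairs]
A pair $(G,H)$ of graphs on $[n]$ is {\em bad} if $G$ and $H$ are non-isomorphic, have the same edge-deck, and have no isolated vertices.
\end{definition}

\begin{theorem}\label{thm:bad}
If $n$ is sufficiently large and $(G,H)$ is a bad pair on $[n]$, then $m<50n\log\log n$.
\end{theorem}

Let us check that this implies Theorem~\ref{thm:main}. Suppose that $G\not\cong H$ have the same edge-deck and $m\ge 50n\log\log n\ge n$. By Lemma~\ref{lem:kelly}, they contain equally many stars of each size. Thus $\sum_v\binom{d_G(v)}{j}=\sum_v\binom{d_H(v)}{j}$ for all $j\ge0$, so $G$ and $H$ have the same degree sequence. Removing their isolated vertices removes the same number of isolated vertices from every member of both edge-decks. We obtain a bad pair with $m$ edges on $n'$ vertices, where $\sqrt n\le n'\le n$. For large $n$, this contradicts Theorem~\ref{thm:bad}.

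\subsection{Exchanging edges}

The following example is a useful guide. As in \cite{GJS}, take disjoint pairs $(e_1,f_1),\dots,(e_m,f_m)$ of edges of $K_n$, and consider the $2^m$ graphs consisting of one edge from each pair. Give such a graph the weight $(-1)^j$, where $j$ is the number of edges $f_i$ that it contains. These weights satisfy the identity in Lemma~\ref{lem:kelly}. Starting from $\{e_1,\dots,e_m\}$, we can exchange any set of edges for their partners. Moreover, however the $f_i$ are coloured red and blue, half of them have the same colour, and so there are at least $2^{m/2}$ exchanges using only that colour.

We now show that $\X$ has similar properties. Colour each non-edge of $G$ red or blue. For $D\subseteq G$, let $r(D)$ be the sum of $\eps(X)$ over all $X$ such that $G\setminus X=D$ and all edges of $X\setminus G$ are red. Define $b(D)$ in the same way for blue. Note that $r(\emptyset)=b(\emptyset)=\eps(G)>0$.

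\begin{lemma}\label{lem:exchange}
For every $D\subseteq G$, we have $r(D)=(-1)^{|D|}\sum_{D'\subseteq D}b(D')$.
\end{lemma}
\begin{proof}
Let $A=G\setminus D$, and let $B$ consist of $D$ and all blue pairs. By inclusion-exclusion and Lemma~\ref{lem:kelly},
\[
r(D)=\sum_{X\supseteq A,\ X\cap B=\emptyset}\eps(X)=\sum_{B'\subseteq B}(-1)^{|B'|}\sum_{X\supseteq A\cup B'}\eps(X)=\sum_{B'\subseteq B}(-1)^{|B'|}\eps(A\cup B').
\]
In a nonzero term, $A\cup B'$ has $m$ edges, so $|B'|=|D|$. The graphs $A\cup B'$ are exactly the graphs $X$ for which $G\setminus X\subseteq D$ and all edges of $X\setminus G$ are blue. Grouping them according to $D'=G\setminus X$ proves the lemma.
\end{proof}

If all non-edges are red, then $b(D')=0$ for $D'\neq\emptyset$, and Lemma~\ref{lem:exchange} becomes
\begin{equation}\label{eq:NW}
\sum_{X:\ G\setminus X=D}\eps(X)=(-1)^{|D|}\eps(G).
\end{equation}
For even $|D|$ the sum must have a positive term, which gives the classical criterion.

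\begin{corollary}[Nash-Williams \cite{NW}]\label{cor:NW}
For every $D\subseteq G$ of even size, there is $X\cong G$ with $G\setminus X=D$.
\end{corollary}

Since $G$ has at most $n!$ copies, we recover M\"uller's inequality $2^{m-1}\le n!$. In particular,
\begin{equation}\label{eq:muller}
m\le n\log n.
\end{equation}

\subsection{Monochromatic exchanges}

Call a set $D\subseteq G$ {\em red-exchangeable} if there is $X\in\X$ such that $G\setminus X=D$ and all edges of $X\setminus G$ are red. Define {\em blue-exchangeable} sets analogously. The next lemma says that, as in the example, one of the colours allows exponentially many exchanges.

\begin{lemma}\label{lem:two}
Colour the non-edges of $G$ red and blue, and let $E\subseteq G$. If $E$ has at most $z$ red-exchangeable subsets and at most $z$ blue-exchangeable subsets, then $|E|\le4\log z+2$.
\end{lemma}
\begin{proof}
Let $W$ be a uniformly random subset of $E$. With probability at least $\frac12$ we have $|W|\ge|E|/2$. By the union bound, the probability that $W$ contains a blue-exchangeable set of size larger than $\log z+1$ is less than $\frac12$. So we can fix $W$ of size at least $|E|/2$ which contains no such set.

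For $D\subseteq W$, view $p(D)=\sum_{D'\subseteq D}b(D')$ as a multilinear polynomial in the indicator vector of $D$. This polynomial is nonzero, as $b(\emptyset)\ne0$, and it has degree $k\le\log z+1$ by the choice of $W$. Pick a monomial of degree $k$ with a nonzero coefficient. This coefficient is unchanged when we assign values to the other $|W|-k$ variables, so each such assignment extends to a point where $p\neq0$. By Lemma~\ref{lem:exchange}, every $D\subseteq W$ with $p(D)\ne0$ is red-exchangeable. Therefore $z\ge2^{|W|-k}\ge2^{|E|/2-\log z-1}$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to prove Theorem~\ref{thm:bad}. From now on $n$ is large, $(G,H)$ is a bad pair on $[n]$, and $\ell:=\log n$.

\subsection{Proof overview}

Let $U$ be the set of vertices of degree larger than $\ell^8$ in $G$. By \eqref{eq:muller}, this set is so small that we can afford to record where a permutation sends each of its vertices. On a component $C$ of $G-U$, a permutation which maps a spanning tree of $C$ into $G$ costs $\ell$ bits for the root and, on average, only $O(\log\ell)$ bits for each other vertex. Hence Corollary~\ref{cor:NW} gives the desired bound unless $G-U$ has many small components which meet many edges. The graph from the introduction is of exactly this kind, so we must exclude this structure by other means.

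We do so in two steps. First, we show by a rank argument that for every set $S$, the components of $G-S$ are of only $O((|S|+1)\ell)$ different types (Lemma~\ref{lem:types}). Thus, if there are many small components, then one type is repeated many times.

Second, we show that a repeated component meets few edges (Lemma~\ref{lem:twins}). The main case concerns the edges between its copies and their common neighbourhood $S$. Here we colour a non-edge red if it meets one of the copies, and blue otherwise. A blue exchange leaves the copies as components, so Lemma~\ref{lem:types} restricts what they can become. A red exchange does not alter the rest of the graph, so the new neighbourhoods in $S$ can be read off, up to their order, from the preimage of $S$. There are therefore few exchanges of either colour, and Lemma~\ref{lem:two} applies.

\subsection{Counting types of components}

\begin{definition}[Classes and types]
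Let $S\subseteq[n]$. Two graphs in $\X$ belong to the same {\em $S$-class} if some isomorphism between them fixes $S$ pointwise. For a graph $X$ and a component $C$ of $X-S$, the {\em $S$-type} of $C$ is the graph on $S\cup C$ formed by the edges of $X$ meeting $C$, considered up to isomorphisms which fix $S$ pointwise.
\end{definition}

For $Y\in\{G,H\}$, the $S$-class of $\pi(Y)$ is determined by $Y$ and the restriction of $\pi^{-1}$ to $S$. Hence
\begin{equation}\label{eq:classes}
\text{$\X$ has at most $2n^{|S|}$ different $S$-classes.}
\end{equation}
The $S$-class of $X$ determines the multiset of $S$-types of the components of $X-S$.

The next proof compares two bounds on the rank of a matrix. The upper bound is the standard one for connection matrices of homomorphism functions \cite{FLS}, and the lower bound is in the spirit of the method of partial derivatives \cite{NisanW}.

\begin{lemma}\label{lem:types}
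For every $X\in\X$ and $S\subseteq[n]$, the components of $X-S$ have at most $2(|S|+1)\ell$ different $S$-types.
\end{lemma}
\begin{proof}
After relabelling, and swapping $G$ and $H$ if necessary, it is enough to consider $G$ itself. Let $C_1,\dots,C_t$ be components of $G-S$ with distinct $S$-types, and let $T$ be their union. Let $G_0$ be the set of edges of $G$ disjoint from $T$, and put $Z=2n^{|S|}$.

A {\em placement} of $C_i$ is an injection $g:C_i\to[n]\setminus S$. We extend $g$ by the identity on $S$, and write $F_g$ for the image of the set of edges of $G$ meeting $C_i$. For $X\in\X$, let $c_i(X)$ be the number of placements $g$ of $C_i$ with $F_g\subseteq X$. Each function $c_i$ is constant on $S$-classes.

By the pigeonhole principle, there is a family $\mathcal I$ of at least $2^t/(n+1)$ sets $I\subseteq[t]$ which all have the same value of $\sum_{i\in I}|C_i|$. Define an $\mathcal I\times\mathcal I$ matrix by
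\[
M(I,J)=\sum_{X\in\X,\ X\supseteq G_0}\eps(X)\prod_{i\in I}c_i(X)\prod_{j\in[t]\setminus J}c_j(X).
\]
The terms from a single $S$-class add up to a matrix of rank at most one. So $M$ has rank at most $Z$, by \eqref{eq:classes}.

\begin{claim}\label{claim:matrix}
The diagonal entries of $M$ are nonzero, and every column has at most $Z$ nonzero entries.
\end{claim}
\begin{proof}
Expand the products in $M(I,J)$ and apply Lemma~\ref{lem:kelly}. This gives
\[
M(I,J)=\sum\eps\Big(G_0\cup\bigcup_{i\in I}F_{g_i}\cup\bigcup_{j\in[t]\setminus J}F_{g'_j}\Big),
\]
where the sum is over all choices of a placement $g_i$ of $C_i$ for each $i\in I$ and a placement $g'_j$ of $C_j$ for each $j\notin J$. Consider a nonzero term $\eps(F)$. As $F\in\X$ has no isolated vertices and no edge of $G_0$ meets $T$, the sets $g_i(C_i)$ and $g'_j(C_j)$ cover $T$. Their sizes add up to $|T|$ by the choice of $\mathcal I$, so they partition $T$. Consequently, $F$ is obtained from $G$ by removing the components $C_j$, $j\in J$, inserting components of the $S$-types of $C_i$, $i\in I$, and relabelling within $T$.

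If $I=J$, then every such $F$ is isomorphic to $G$, and so all nonzero terms are positive. The identity placements give $F=G$, whence $M(I,I)>0$.

In general, the $S$-type of $C_i$ occurs in $F$ as often as in $G$, plus one if $i\in I$, minus one if $i\in J$. For fixed $J$, the set $I$ is therefore determined by the $S$-class of $F$. Now use \eqref{eq:classes}.
\end{proof}

Choose at most $Z$ columns which span the column space of $M$. No row of $M$ is zero, so each row has a nonzero entry in one of these columns. By Claim~\ref{claim:matrix}, we get $|\mathcal I|\le Z^2$. Thus $2^t\le4(n+1)n^{2|S|}\le n^{2|S|+2}$, which proves the lemma.
\end{proof}

\subsection{Repeated components meet few edges}

Recall that $U$ is the set of vertices of degree larger than $\ell^8$ in $G$. We refer to the components of $G-U$ as {\em pieces}. For a piece $C$, let $w(C)$ be the number of edges of $G$ which meet $C$.

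\begin{lemma}\label{lem:twins}
Let $C$ be a piece with $w(C)\le2\ell^2$. If at least $\ell^4$ pieces have the same $U$-type as $C$, then $w(C)\le36|C|\log\ell$.
\end{lemma}
\begin{proof}
Put $K=\lceil\ell^4\rceil$ and $c=|C|$. Take distinct pieces $C_1,\dots,C_K$ of the $U$-type of $C$, and let $T$ be their union. These pieces all have the same set $S\subseteq U$ of outside neighbours. We have $|S|\le2\ell^2$ and $c\le w(C)+1\le3\ell^2$, so $Kc\le4\ell^6$. By \eqref{eq:classes} and Lemma~\ref{lem:types}, the following hold for large $n$.
\begin{itemize}
\item[(a)] There are at most $2^K$ different $S$-classes.
\item[(b)] Given the $S$-class of $X\in\X$, there are at most $K$ possibilities for the $S$-type of a component of $X-S$.
\end{itemize}
We bound the edges leaving $C$ and the edges inside $C$ separately.

\begin{claim}\label{claim:out}
Every $v\in C$ has at most $29\log\ell$ neighbours in $S$.
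\end{claim}
\begin{proof}
Let $d$ be the number of these neighbours. For each $i$, choose $v_i\in C_i$ with the same neighbours in $S$ as $v$. Let $E$ be the set of the $Kd$ edges of $G$ between $\{v_1,\dots,v_K\}$ and $S$. Colour a non-edge of $G$ red if it meets $T$, and blue otherwise. If $G\setminus X=D\subseteq E$, then $D$ is determined by the $K$ sets $N_X(v_i)\cap S$. We bound the number of possibilities for these sets when the $S$-class of $X$ is given.

Suppose first that all edges of $X\setminus G$ are red. Then $X$ and $G$ agree on all pairs disjoint from $T$. The $S$-class of $X$ determines the multiset of the sets $N_X(x)\cap S$ over all $x\notin S$. For $x\notin S\cup T$ these sets are the same as in $G$. Subtracting them, we find the multiset of the sets $N_X(x)\cap S$ over $x\in T$. So there are at most $|T|=Kc$ possibilities for each $N_X(v_i)\cap S$.

Suppose next that all edges of $X\setminus G$ are blue. Then no edge meeting $T$ has been added, and no edge inside $T$ has been removed. Hence each $C_i$ is a component of $X-S$. By (b), there are at most $K$ choices for its $S$-type, and then at most $c$ choices for the role of $v_i$ in this type. Again there are at most $Kc$ possibilities for each $N_X(v_i)\cap S$.

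Using (a), we conclude that $E$ has at most $2^K(Kc)^K\le\ell^{7K}$ exchangeable subsets of each colour. Lemma~\ref{lem:two} gives $Kd\le28K\log\ell+2$, and the claim follows.
\end{proof}

\begin{claim}\label{claim:in}
The number of edges inside $C$ is at most $7c\log\ell$.
\end{claim}
\begin{proof}
Denote this number by $q$. Fix a spanning tree of each $C_i$, and let $E$ be the set of the other $K(q-c+1)$ edges inside $C_1,\dots,C_K$. Let $D\subseteq E$ have even size, and use Corollary~\ref{cor:NW} to find $X\cong G$ with $G\setminus X=D$.

We first show that each $C_i$ is a component of $X-S$. All edges of $G$ meeting $U$ belong to $X$, so the vertices of $U$ have degree larger than $\ell^8$ in $X$. Since $X\cong G$, there are no other vertices of such degree in $X$, and so every isomorphism from $G$ to $X$ maps $U$ to itself. In particular, the sum of the degrees over $U$ is the same in both graphs, which means that no edge of $X\setminus G$ meets $U$. Also, $X-U$ and $G-U$ have equally many components. Every piece remains connected in $X$, so the components of $X-U$ are exactly the pieces. Thus all outside neighbours of $C_i$ in $X$ lie in $S$, as needed.

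The $S$-type of $C_i$ in $X$ leaves at most $c!$ possibilities for the labelled graph $X[C_i]$, and these $K$ graphs determine $D$. By (a) and (b),
\[
2^{K(q-c+1)-1}\le2^K(K\cdot c!)^K.
\]
It follows that $q\le c+1+\log K+c\log c\le c\log(4Kc)\le7c\log\ell$.
\end{proof}

Claims~\ref{claim:out} and \ref{claim:in} together give $w(C)\le36c\log\ell$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bad}}

Call a piece $C$ {\em rich} if $w(C)>36|C|\log\ell$.

\begin{lemma}\label{lem:rich}
We have $|U|\le2n/\ell^7$, and there are at most $n/\ell$ rich pieces.
\end{lemma}
\begin{proof}
By \eqref{eq:muller}, $|U|\le2m/\ell^8\le2n/\ell^7$. So by Lemma~\ref{lem:types}, the pieces have at most $2(|U|+1)\ell\le5n/\ell^6$ different $U$-types. By Lemma~\ref{lem:twins}, each type accounts for fewer than $\ell^4$ rich pieces with $w(C)\le2\ell^2$. Since every edge meets at most one piece, at most $m/(2\ell^2)\le n/(2\ell)$ pieces have $w(C)>2\ell^2$. The number of rich pieces is therefore at most $5n/\ell^2+n/(2\ell)\le n/\ell$.
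\end{proof}

We finish by counting permutations along spanning trees. Counts of this kind are familiar from the earlier results on special classes of graphs; see \cite{Bondy,Pyber}.

\begin{proof}[Proof of Theorem~\ref{thm:bad}]
Fix a rooted spanning tree in each rich piece. Let $V'$ be the union of $U$ and the rich pieces, and let $E$ be the set of edges of $G[V']$ which lie in none of the trees. Every edge outside $G[V']$ meets a piece which is not rich, so
\begin{equation}\label{eq:E}
|E|\ge m-36n\log\ell-n.
\end{equation}
By Corollary~\ref{cor:NW}, for each $D\subseteq E$ of even size there is $\sigma\in S_n$ such that $D=\{e\in G:\sigma(e)\notin G\}$. The restriction of $\sigma$ to $V'$ determines $D$, and $\sigma$ maps every tree edge to an edge of $G$. We specify this restriction in three steps.
\begin{enumerate}
\item Choose the images of the vertices of $U$ and of the roots. By Lemma~\ref{lem:rich}, there are at most $n^{2n/\ell}=2^{2n}$ choices.
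\item For each tree vertex $x$ with parent $y$, draw an arrow from $\sigma(x)$ to $\sigma(y)$, and choose the resulting set of arrows. Each arrow follows an edge of $G$, and each vertex has at most one outgoing arrow. By the AM--GM inequality and \eqref{eq:muller}, the number of choices is at most $\prod_v(d_G(v)+1)\le(2m/n+1)^n\le(3\ell)^n$.
\item Choose the images of the remaining vertices of $V'$, moving down from the roots. If $x$ has parent $y$, then $\sigma(x)$ is the tail of an arrow pointing to $\sigma(y)$. The number of such arrows is the number of children of $y$, which is at most $\ell^8$ because $y\notin U$. This gives at most $\ell^{8n}$ choices in total.
\end{enumerate}
Hence $2^{|E|-1}\le(12\ell^9)^n$. Combined with \eqref{eq:E}, this yields $m\le45n\log\ell+5n<50n\log\ell$.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

We have shown that a counterexample to Harary's conjecture on $n$ vertices has average degree $O(\log\log n)$. A natural next step is to bound the average degree by an absolute constant. Our proof does not achieve this. In \eqref{eq:classes} we spend $\log n$ bits on each vertex of $S$, which forces the degree threshold defining $U$ to be a power of $\log n$. The logarithm of this threshold then appears in the final count.

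M\"uller's argument applies verbatim to $r$-uniform hypergraphs, and one may ask whether Theorem~\ref{thm:main} extends to them. Lemma~\ref{lem:two} makes no use of the uniformity. However, an edge with at least two vertices in a piece and another vertex in $U$ is handled by neither Claim~\ref{claim:out} nor Claim~\ref{claim:in}, so an additional argument would be needed.

\appendix
\section{Tightness for the classical criterion}

\begin{proposition}\label{prop:barrier}
For infinitely many $n$, there is a graph $G$ with $n$ vertices and $(\frac12-o(1))n\log n$ edges such that every $D\subseteq G$ equals $G\setminus X$ for some copy $X$ of $G$ on the same vertex set.
\end{proposition}
\begin{proof}
The vertices of $G$ are the elements and the subsets of $[h]$, and each subset is joined to its elements. So $n=2^h+h$ and $m=h2^{h-1}$. Let $\Gamma$ be the group of all permutations of the vertices which fix each element of $[h]$. Distinct subsets have distinct neighbourhoods, so the graphs $\rho(G)$, $\rho\in\Gamma$, are distinct. Define $\eps(\rho(G))=\sgn(\rho)$, and let $\eps$ vanish on all other graphs.

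We claim that $\eps$ satisfies the identity in Lemma~\ref{lem:kelly}. This is immediate if $|F|\ge m$. If $|F|<m$, then
\[
(m-|F|)\sum_{X\supseteq F}\eps(X)=\sum_{e\in G}\ \sum_{\rho\in\Gamma:\ F\subseteq\rho(G-e)}\sgn(\rho).
\]
Suppose that $e$ joins the set $A$ to the element $i$. Then $A$ and $A\setminus\{i\}$ have the same neighbourhood in $G-e$, so the transposition of these two vertices is an automorphism of $G-e$. Composing with it pairs up the terms of the inner sum with opposite signs, which proves the claim.

The derivation of \eqref{eq:NW} used only this identity and the fact that $\eps$ is supported on graphs with $m$ edges. Hence $\sum_{X:\,G\setminus X=D}\eps(X)=(-1)^{|D|}\ne0$ for every $D\subseteq G$, and the proposition follows.
\end{proof}

This example also shows where our proof goes beyond Lemma~\ref{lem:kelly}. Here isomorphic graphs can have opposite signs. For a bad pair they cannot, and this is what makes the diagonal entries in Claim~\ref{claim:matrix} nonzero.

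\end{document}
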